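\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Conformal removability of Brownian and H\"older graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{30C62, 60G15, 60G17, 60G22}

\begin{abstract}
The graph of a function is known to be conformally removable when the function is H\"older continuous of order larger than $2/3$, and counterexamples are known for every order smaller than $1/2$. These results leave a gap, and they do not decide the case of Brownian motion. In this work, we show that a graph is not removable when the function has an exponent below $2/3$ and its occupation measure satisfies a two-scale estimate of 2-microlocal type. For Gaussian processes, this estimate follows from moment bounds. We also prove removability at the exponent $2/3$ itself. As applications, the graph of Brownian motion is almost surely not conformally removable, the graph of fractional Brownian motion is removable if and only if $H\geq 2/3$, and all $\alpha$-H\"older graphs are removable if and only if $\alpha\geq 2/3$. Multifractional Brownian motion is treated as well.
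\end{abstract}

\maketitle

\section{Introduction}

The local regularity of a function has consequences for the conformal geometry of its graph. A compact set is said to be \emph{conformally removable} if a homeomorphism of the plane which is conformal off this set has to be conformal everywhere. For a curve, this property ensures that the curve is determined by its conformal welding. Lipschitz graphs are removable, but some continuous graphs are not \cite{Ka}. Two examples show what is missing between these extremes.

\medskip

Consider first a standard Brownian motion $B$ and its graph
\[
\Gamma=\{(t,B_t);\ 0\leq t\leq 1\}.
\]
Doherty and Miller \cite{DM} proved that, almost surely, $\Gamma$ is removable for continuous $W^{1,\infty}$ functions, but not for continuous $W^{1,p}$ functions when $p<\infty$. Neither statement decides whether $\Gamma$ is conformally removable.

Consider next a function which is H\"older continuous of order $3/5$. It is too rough for the criterion of Jones and Smirnov \cite{JS}, which gives removability for orders larger than $2/3$. It is too regular for the construction of Kaufman \cite{Ka}, which gives counterexamples of order smaller than $1/2$. Tecu \cite{Te} showed that $2/3$ is the threshold for continuous $W^{1,2}$ functions. To our knowledge, the conformal problem has remained open for all orders in $[1/2,2/3]$.

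\medskip

Our aim is to settle both questions. We prove the following.
\begin{itemize}
\item The graph of Brownian motion is almost surely not conformally removable. Some homeomorphism of the plane, conformal off the graph, maps it onto a set of positive area (Corollary \ref{corbm}).
\item The same holds for fractional Brownian motion of index $H<2/3$, whereas the graph is almost surely removable for $H\geq2/3$ (Theorem \ref{thfbm}).
\item Every $\alpha$-H\"older graph is removable if and only if $\alpha\geq 2/3$ (Theorem \ref{thholder}).
\end{itemize}

Our probabilistic estimate resembles those in the stochastic 2-microlocal analysis of Herbin and L\'evy V\'ehel \cite{HLV}. They bound an increment by powers of two scales, namely its own size and the size of the window in which it is observed. They then turn moment bounds of this form into almost sure ones, by the Borel--Cantelli lemma on a dyadic grid with two indices. We apply a similar Borel--Cantelli argument to the occupation measure of the process. The two-scale estimate allows us to spread a mass over each level set of the path, with control of two derivatives with respect to the level. These masses define a horizontal deformation of the plane which opens the graph into a set of positive area. Its distortion is unbounded in general. The main new step is to cancel this distortion by a second, vertical, deformation.

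\medskip

Section \ref{secback} recalls what we need about quasiconformal maps. Section \ref{secmain} contains the general results: a criterion for non-removability, a criterion for removability, and their consequences for Gaussian processes. The examples are treated in section \ref{secappl}. Two technical proofs are postponed to section \ref{secproofs}.

\section{Background: Removable sets and quasiconformal maps}\label{secback}

We identify $\R^2$ with $\C$. The letter $C$ denotes constants which may change from line to line. For a continuous function $f:[0,1]\to\R$, we write $\Gamma_f$ for its graph and $\osc_I f$ for its oscillation on an interval $I$. The interval $[0,1]$ may be replaced everywhere by any compact interval, with dyadic intervals defined relative to it.

\begin{definition}
A compact set $K\subset\C$ is \emph{conformally removable} if every homeomorphism of $\C$ which is holomorphic on $\C\setminus K$ is of the form $z\mapsto az+b$.
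\end{definition}

A compact subset of a removable set is removable. A sense-preserving homeomorphism $\Psi$ between open sets is \emph{quasiconformal} if it belongs to $W^{1,2}_{loc}$ and
\begin{equation}\label{eqqc}
|D\Psi|^2\leq C\det D\Psi\quad\text{a.e.},
\end{equation}
where $|\cdot|$ is the Hilbert--Schmidt norm. We use two classical facts (see \cite{AB,AIM}).
\begin{itemize}
\item If $\Psi$ is quasiconformal on an open set $U$, there is a quasiconformal homeomorphism $G$ of $\C$ such that $G\circ\Psi$ is holomorphic on $U$. This is the measurable Riemann mapping theorem, applied to the Beltrami coefficient of $\Psi^{-1}$ extended by $0$.
\item Quasiconformal maps send sets of positive area to sets of positive area.
\end{itemize}
Since a graph has zero area, these facts give the following standard reduction.

\begin{lemma}\label{lemred}
Assume that some homeomorphism $\Psi$ of $\C$ is quasiconformal off $\Gamma_f$ and maps $\Gamma_f$ onto a set of positive area. Then some homeomorphism of $\C$ is holomorphic off $\Gamma_f$ and maps $\Gamma_f$ onto a set of positive area. In particular, $\Gamma_f$ is not conformally removable.
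\end{lemma}

\section{Removability of the graphs of random processes}\label{secmain}

\subsection{Two-scale regularity of the occupation measure}

Fix a smooth even function $\psi\geq0$, supported in $[-1,1]$ and of integral $1$, and set $\psi_r=r^{-1}\psi(\cdot/r)$. The occupation density of $f$ on $I$, seen at resolution $r$, is
\[
L_r(y,I)=\int_I\psi_r(y-f(t))\,dt.
\]

\begin{definition}\label{defreg}
Let $H\in(0,1)$ and $\eps>0$. A continuous function $f$ is \emph{$(H,\eps)$-regular} if there is a constant $C$ such that, for all dyadic intervals $I\subset[0,1]$ and all $r=2^{-m}\leq|I|^H$,
\begin{align}
\osc_I f&\leq C|I|^{H-\eps},\label{R1}\\
\sup_{y}|L_r(y,I)-L_{r/2}(y,I)|&\leq C\Big(\frac r{|I|^H}\Big)^{1/10}|I|^{1-H-\eps}.\label{R2}
\end{align}
\end{definition}

Inequality (\ref{R2}) is of 2-microlocal type: it involves both the resolution $r$ and the size of the window $I$. The value $1/10$ is only a convenient choice.

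Summing (\ref{R2}) over dyadic $r$ shows that $L_r(\cdot,I)$ converges uniformly to a continuous function $L(\cdot,I)$. This function is the density of the occupation measure of $f$ on $I$. It is additive in $I$, it vanishes off $f(I)$, and
\begin{equation}\label{eqL}
|L(y,I)-L_r(y,I)|\leq C\Big(\frac r{|I|^H}\Big)^{1/10}|I|^{1-H-\eps},
\qquad L(y,I)\leq C|I|^{1-H-\eps}.
\end{equation}
The second bound follows from the first with $r$ comparable to $|I|^H$, because $L_r\leq C|I|/r$.

\medskip

Let us compare our approach with earlier work on removability; a survey is given in \cite{Yo}. Gehring \cite{Ge} showed that the product of a Cantor set and an interval is not removable. The idea is to open the set by a map $(x,y)\mapsto(x+u(x,y),y)$, where $u$ has singular increments along horizontal lines. Kaufman \cite{Ka} carried out a construction of this kind inside a graph, and Bishop \cite{Bi} built other non-removable curves. The Sobolev counterexamples of Tecu \cite{Te} and of Doherty and Miller \cite{DM}, which are the closest to our work, also rest on a function with singular increments on the level sets. We borrow this idea for our first deformation. In the other direction, sufficient conditions for removability are given in \cite{JS}, and in \cite{KMS} for SLE$_4$.

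Two obstacles prevent these constructions from answering our questions. First, a map $(x+u,y)$ satisfies (\ref{eqqc}) only if $\nabla u$ is bounded off the graph. For Brownian motion, the $W^{1,\infty}$ theorem of \cite{DM} then forces $u$ to be Lipschitz, so that a map of this form cannot open the graph. Second, a continuous function with square-integrable gradient off the graph, as in \cite{Te,DM}, provides neither injectivity nor a pointwise bound on the distortion.

\subsection{Non-removability below the exponent $2/3$}

\subsubsection{Deterministic result}

Let $1\geq w_0>w_1>\cdots$ be powers of $2$, and let $I_0=[0,w_0]$. We denote by $\D_n$ the family of closed dyadic intervals of length $w_n$ contained in $I_0$. For $I\in\D_n$, the notation $I'\prec I$ means that $I'\in\D_{n+1}$ and $I'\subset I$. Such an $I'$ is called a child of $I$.

\begin{definition}\label{defcas}
A \emph{cascade} on $f$ is a family of smooth functions $m_I:\R\to[0,\infty)$, indexed by $I\in\bigcup_n\D_n$, with the following properties.
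\begin{enumerate}
\item[(M1)] One has $m_I=\sum_{I'\prec I}m_{I'}$, and $m_I(y)=0$ for $y\notin f(I)$. Moreover $m_{I_0}\not\equiv0$ and $|m_{I_0}'|\leq1/10$.
\item[(M2)] There are positive numbers $a_n,D_n$ such that, for $I\in\D_n$, the function $l_I=w_n+m_I$ satisfies
\[
l_I\leq a_n,\qquad \sum_{I'\prec I}|m_{I'}^{(j)}|\leq D_n^j\,l_I\quad(j=1,2).
\]
\item[(M3)] One has $\sum_na_n<\infty$ and
\[
\sum_{n\geq0}w_nD_n\Big(1+\sum_{k\leq n}a_kD_k\Big)\leq\frac1{30}.
\]
\end{enumerate}
\end{definition}

One should think of $m_I(y)$ as a mass carried by the level set $\{x\in I;\ f(x)=y\}$. For a function of exponent $H$, the natural orders of magnitude are $a_n\approx w_n^{1-H}$ and $D_n\approx w_n^{-H}$. Thus $w_nD_n^2a_n\approx w_n^{2-3H}$, which is the origin of the threshold $2/3$. For $H\in(0,2/3)$, we set
\begin{equation}\label{eqdelta}
\delta(H)=\frac{\min(H,\,2-3H)}{20},\qquad \eps(H)=\delta(H)^4.
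\end{equation}

\begin{proposition}\label{propcas}
If $H\in(0,2/3)$ and $f$ is $(H,\eps(H))$-regular, there exists a cascade on $f$.
\end{proposition}

The proof is given in section \ref{secproofcas}. The next statement is the core of the paper.

\begin{proposition}\label{propmap}
If there exists a cascade on $f$, then some homeomorphism of $\C$ is quasiconformal off $\Gamma_f$ and maps $\Gamma_f$ onto a set of positive area.
\end{proposition}

\begin{proof}
\emph{Step 1: the horizontal deformation.}
Let $\kappa_I(x)=|I\cap(-\infty,x]|/|I|$, and define
\[
\xi_N(x,y)=x+\sum_{I\in\D_N}m_I(y)\kappa_I(x),\qquad u_n=\xi_{n+1}-\xi_n.
\]
The function $u_n$ vanishes for $x\notin I_0$. For $x\in I\in\D_n$, (M1) gives
\[
u_n(x,y)=\sum_{I'\prec I}m_{I'}(y)\big(\kappa_{I'}(x)-\kappa_I(x)\big).
\]
Hence $u_n$ vanishes at the endpoints of $I$, and by (M2),
\begin{equation}\label{equn}
|u_n|\leq a_n,\qquad|\partial_y^ju_n(x,y)|\leq D_n^j\,l_I(y)\quad(j=1,2).
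\end{equation}
In particular,
\begin{equation}\label{eqslope}
|\partial_y\xi_n|\leq\frac1{10}+\sum_{k<n}a_kD_k.
\end{equation}
Moreover, if $I=[\alpha,\alpha+w_n]\in\D_n$ and $N\geq n$, then $\xi_N(\cdot,y)$ maps $I$ onto the interval with left endpoint $\xi_n(\alpha,y)$ and length $l_I(y)$.

The map $\Phi_N(x,y)=(\xi_N(x,y),y)$ is a bi-Lipschitz homeomorphism of the plane, and $\partial_x\xi_N\geq1$. By (\ref{equn}), $\xi_N$ converges uniformly to a continuous function $\xi$, such that $\xi-x$ is bounded and non-decreasing in $x$. Therefore $\Phi=(\xi,y)$ is a homeomorphism of the plane. Since $\Phi^{-1}$ is $1$-Lipschitz on horizontal lines, $\Phi_N^{-1}\to\Phi^{-1}$ uniformly.

\medskip
\emph{Step 2: the vertical deformation.}
For $I=[\alpha,\alpha+w_n]\in\D_n$ and $x\in I$, set
\[
P_I(x,y)=\int_\alpha^x\partial_yu_n(t,y)\,dt,\qquad
c_I(y)=\frac{P_I(\alpha+w_n,y)}{l_I(y)}.
\]
By (\ref{equn}) and the inequality $|l_I'|\leq D_nl_I$,
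\begin{equation}\label{eqPc}
|P_I|\leq w_nD_na_n,\quad|\partial_yP_I|\leq w_nD_n^2a_n,\quad
|c_I|\leq w_nD_n,\quad|c_I'|\leq2w_nD_n^2.
\end{equation}
For $N>n$, define
\[
v_{n,N}(x,y)=P_I(x,y)-c_I(y)\big(\xi_N(x,y)-\xi_n(\alpha,y)\big)\qquad(x\in I\in\D_n),
\]
and $v_{n,N}=0$ for $x\notin I_0$. The choice of $c_I$ makes this expression vanish at both endpoints of $I$. Thus $v_{n,N}$ is Lipschitz and compactly supported, and $|v_{n,N}|\leq2w_nD_na_n$. We set
\[
v_N=\sum_{n<N}v_{n,N},\qquad\Psi_N(x,y)=\big(\xi_N(x,y),\,y-v_N(x,y)\big).
\]

Let us compute $D\Psi_N$ at a point $(x,y)$ where $x$ is not an endpoint of an interval of $\D_N$. Write
\[
p=\partial_x\xi_N\geq1,\qquad b=\partial_y\xi_N,\qquad b_0=\partial_y\xi_0\in[-\tfrac1{10},\tfrac1{10}].
\]
Since $\sum_{n<N}\partial_yu_n=b-b_0$, we find
\[
\partial_xv_N=b-b_0-cp,\qquad\partial_yv_N=e-cb,
\]
where
\[
c=\sum c_I,\qquad
e=\sum\Big[\partial_yP_I-c_I'\,\big(\xi_N-\xi_n(\alpha,y)\big)+c_I\,\partial_y\xi_n(\alpha,y)\Big].
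\]
Both sums run over the intervals $I=[\alpha,\alpha+w_n]\in\D_n$, $n<N$, which contain $x$. They are empty if $x\notin I_0$. By (\ref{eqslope}), (\ref{eqPc}) and (M3),
\[
|c|\leq\frac1{30},\qquad
|e|\leq\sum_n\Big[3w_nD_n^2a_n+w_nD_n\Big(\frac1{10}+\sum_{k<n}a_kD_k\Big)\Big]\leq\frac1{10}.
\]
We obtain
\begin{equation}\label{eqD}
D\Psi_N=\begin{pmatrix}p&b\\-b+b_0+cp&1-e+cb\end{pmatrix},\qquad
\det D\Psi_N=p(1-e)+b(b-b_0).
\end{equation}
No bound on $b$ or $p$ will be needed.

\medskip
\emph{Step 3: the limit is a homeomorphism.}
The map $\Theta_N=\Psi_N\circ\Phi_N^{-1}$ is Lipschitz, and it has the form $(s,y)\mapsto(s,\eta_N(s,y))$. Almost everywhere,
\[
(\partial_y\eta_N)\circ\Phi_N=\frac{\det D\Psi_N}{\det D\Phi_N}
=1-e+\frac{b(b-b_0)}p\geq\frac9{10}-\frac1{400}\geq\frac12.
\]
It follows that
\begin{equation}\label{eqexp}
\eta_N(s,y')-\eta_N(s,y)\geq\tfrac12(y'-y)\qquad(y<y')
\end{equation}
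for almost every $s$, and then for every $s$ by continuity.

Each $v_{n,N}$ converges uniformly as $N\to\infty$, and the bounds $2w_nD_na_n$ are summable. Hence $v_N$ converges uniformly to a continuous compactly supported function $v$. So $\Theta_N$ converges uniformly to a continuous map $\Theta=(s,\eta)$, at bounded distance from the identity, which also satisfies (\ref{eqexp}). Such a map is a proper bijection, hence a homeomorphism. We conclude that
\[
\Psi=\lim_N\Psi_N=\Theta\circ\Phi
\]
is a sense-preserving homeomorphism of the plane.

\medskip
\emph{Step 4: the distortion is bounded off the graph.}
Let $(x_0,y_0)\notin\Gamma_f$. By continuity of $f$, there are a neighbourhood $U\times V$ of this point and an integer $N$ such that $f(I)\cap V=\emptyset$ for every $I\in\D_N$ which meets $U$. By (M1), the masses of these intervals and of all their descendants vanish on $V$. Consequently, on $U\times V$, we have $p=1$, $\xi=\xi_N$ and $\Psi=\Psi_N$.

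Thus $\Psi$ is locally Lipschitz off $\Gamma_f$. There, (\ref{eqD}) gives almost everywhere
\begin{align*}
\det D\Psi&\geq\tfrac9{10}+b^2-\tfrac1{10}|b|\geq\tfrac45(1+b^2),\\
|D\Psi|^2&\leq1+b^2+\big(|b|+\tfrac15\big)^2+\big(\tfrac{11}{10}+\tfrac1{10}|b|\big)^2\leq4(1+b^2).
\end{align*}
This is (\ref{eqqc}) with $C=5$.

\medskip
\emph{Step 5: the image of the graph has positive area.}
Fix $y$. The function $\xi(\cdot,y)$ maps $I_0$ onto an interval of length $w_0+m_{I_0}(y)$. By Step 4, it is a translation on each component of $\{x\in I_0;\ f(x)\neq y\}$. The image of the level set $\{f=y\}$ therefore has measure at least $m_{I_0}(y)$. By Fubini's theorem, $\Phi(\Gamma_f)$ has area at least $\int m_{I_0}>0$. By (\ref{eqexp}) and Fubini's theorem again, $\Psi(\Gamma_f)$ has at least half this area.
\end{proof}

\begin{remark}
Off the graph, the differential of $\Phi$ is the shear $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$, whose distortion grows like $b^2$. The terms $P_I$ turn it into a matrix close to the similarity $\left(\begin{smallmatrix}1&b\\-b&1\end{smallmatrix}\right)$. The terms $c_I$ prevent these corrections from accumulating along horizontal lines.
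\end{remark}

Propositions \ref{propcas} and \ref{propmap}, together with Lemma \ref{lemred}, give our criterion for non-removability.

\begin{theorem}\label{thnon}
Let $H\in(0,2/3)$, and let $f$ be $(H,\eps(H))$-regular. Then some homeomorphism of $\C$ is holomorphic off $\Gamma_f$ and maps $\Gamma_f$ onto a set of positive area.
\end{theorem}

\subsubsection{Almost sure result}

Let $X=\{X_t;\ t\in[0,1]\}$ be a continuous Gaussian process, with natural filtration $(\F_t)$. Its regularity in the sense of Definition \ref{defreg} can be read from its variances.

\begin{proposition}\label{propgauss}
Let $H\in(0,2/3)$ and $0<\eps\leq\min(H,1/10)$. Assume that there is a constant $C>0$ such that, for all $s<t$,
\begin{equation}\label{eqG}
E[(X_t-X_s)^2]\leq C(t-s)^{2H-\eps},\qquad
\Var(X_t\mid\F_s)\geq C^{-1}(t-s)^{2H+\eps}.
\end{equation}
Then the paths of $X$ are almost surely $(H,\eps)$-regular.
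\end{proposition}

Estimates of this nature for local times go back to Berman \cite{Be}; see also \cite{GH}. We need a version which tolerates two different exponents in (\ref{eqG}). It is proved in section \ref{secproofgauss}, with a final Borel--Cantelli step along the lines of \cite{HLV}.

\subsection{Removability from the exponent $2/3$ on}

The following criterion includes the critical exponent, which is not covered by the results of \cite{JS,Te} quoted above.

\begin{theorem}\label{threm}
Let $f$ be continuous on $[0,1]$, and assume that
\begin{equation}\label{eqcube}
\liminf_{n\to\infty}\ 2^n\sum_{k=0}^{2^n-1}\big(\osc_{[k2^{-n},(k+1)2^{-n}]}f\big)^3<\infty.
\end{equation}
Then $\Gamma_f$ is conformally removable.
\end{theorem}

\begin{proof}
Let $F$ be a homeomorphism of $\C$ which is holomorphic off $\Gamma_f$. Denote by $F_x,F_y$ its pointwise partial derivatives. They are locally square integrable in the plane, since $F$ maps bounded sets to sets of finite area.

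A vertical line meets $\Gamma_f$ at most once. Hence $F$ is locally absolutely continuous on almost every vertical line, and $\partial_yF=F_y$ as distributions. The distribution $T=\partial_xF-F_x$ is supported in $\Gamma_f$. It suffices to prove that $T=0$, for then $F$ is entire by Weyl's lemma, and an injective entire function is affine.

For a compactly supported Lipschitz function $\varphi$, let
\[
\Lambda(\varphi)=\int(F_y\,\partial_x\varphi-F_x\,\partial_y\varphi).
\]
If $\varphi$ is smooth, then $\Lambda(\varphi)=T(\partial_y\varphi)$. Therefore $\Lambda(\varphi)=0$ whenever $\partial_y\varphi$ vanishes near $\Gamma_f$. By mollification, this remains true for Lipschitz $\varphi$. We now approximate any test function by functions of this kind.

Extend $f$ by constants to $\R$, and let $w=2^{-n}$ and $o_k=\osc_{[kw,(k+1)w]}f$. Let $f_w$ and $\rho_w$ be the piecewise linear functions with nodes $kw$ such that
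\[
f_w(kw)=f(kw),\qquad\rho_w(kw)=w+o_{k-1}+o_k.
\]
On $[kw,(k+1)w]$, with $O_k=o_{k-1}+o_k+o_{k+1}$, we have
\[
|f-f_w|<\rho_w\leq w+O_k,\qquad|f_w'|+|\rho_w'|\leq2O_k/w.
\]
Fix a Lipschitz function $\vartheta$ such that $\vartheta(t)=t$ for $|t|\leq1$ and $\vartheta(t)=0$ for $|t|\geq2$. For a test function $\varphi$, set
\[
\varphi_w(x,y)=\varphi\Big(x,\ y-\rho_w(x)\,\vartheta\Big(\frac{y-f_w(x)}{\rho_w(x)}\Big)\Big).
\]
On the open set $\{|y-f_w|<\rho_w\}$, which contains $\Gamma_f$, this function depends only on $x$. So $\Lambda(\varphi_w)=0$.

All the $\varphi_w$ and $\varphi$ are supported in a fixed square $Q$. They coincide outside $N_w=Q\cap\{|y-f_w|\leq2\rho_w\}$, and the area of $N_w$ tends to $0$. Summing over the $O(1/w)$ relevant values of $k$, we get
\[
\int_{N_w}|\nabla(\varphi_w-\varphi)|^2\leq C\sum_kw(w+O_k)\Big(1+\frac{O_k}w\Big)^2
\leq C\Big(w+\frac1w\sum_ko_k^3\Big).
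\]
By (\ref{eqcube}), this is bounded along a sequence $w\to0$. Along this sequence,
\[
|\Lambda(\varphi)|=|\Lambda(\varphi-\varphi_w)|\leq C\,\|(F_x,F_y)\|_{L^2(N_w)}\longrightarrow0.
\]
Thus $\partial_yT=0$. Since $T$ has compact support, $T=0$.
\end{proof}

\subsection{Which Gaussian graphs are removable?}

The two criteria combine as follows.

\begin{theorem}\label{thgauss}
Let $X=\{X_t;\ t\in[0,1]\}$ be a continuous Gaussian process.
\begin{enumerate}
\item[(i)] If $E[(X_t-X_s)^2]\leq C|t-s|^{4/3}$ for all $s,t$, then $\Gamma_X$ is almost surely conformally removable.
\item[(ii)] Assume that (\ref{eqG}) holds on some subinterval, with $H\in(0,2/3)$ and $\eps=\eps(H)$. Then, almost surely, some homeomorphism of $\C$ is holomorphic off $\Gamma_X$ and maps $\Gamma_X$ onto a set of positive area.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (ii) follows from Proposition \ref{propgauss} and Theorem \ref{thnon}, applied on the subinterval.

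For (i), divide an interval $I$ into $2^j$ equal parts. The largest of the corresponding Gaussian increments has $L^3$ norm at most $C\sqrt{j+1}\,(2^{-j}|I|)^{2/3}$. Summing over $j$ gives $E[(\osc_IX)^3]\leq C|I|^2$. The quantity in (\ref{eqcube}) thus has bounded expectation, and its lower limit is almost surely finite by Fatou's lemma. Theorem \ref{threm} applies.
\end{proof}

\section{Applications to some classical processes and to H\"older graphs}\label{secappl}

\subsection{Fractional Brownian motion}

Let $W$ be a two-sided Brownian motion. For $t\geq0$ and $h\in(0,1)$, set
\begin{equation}\label{eqY}
Y(t,h)=\int_{-\infty}^t\big[(t-u)^{h-1/2}-(-u)^{h-1/2}\mathbf 1_{u<0}\big]\,dW_u.
\end{equation}
Up to a multiplicative constant, which does not affect the hypotheses of Theorem \ref{thgauss}, $B^H=Y(\cdot,H)$ is the fractional Brownian motion of index $H$ \cite{MVN}. For $0\leq s<t$,
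\begin{equation}\label{eqfbm}
\begin{aligned}
E[(Y(t,h)-Y(s,h))^2]&=c(h)(t-s)^{2h},\\
\Var\big(Y(t,h)\mid W_u,\ u\leq s\big)&=\frac{(t-s)^{2h}}{2h}.
\end{aligned}
\end{equation}

\begin{theorem}\label{thfbm}
Let $B^H$ be a fractional Brownian motion. With probability one, the following holds for every interval $[a,b]$ with $0\leq a<b$.
\begin{itemize}
\item If $H\geq2/3$, the graph of $B^H$ over $[a,b]$ is conformally removable.
\item If $H<2/3$, it is not. It is mapped onto a set of positive area by a homeomorphism of $\C$ which is holomorphic on its complement.
\end{itemize}
\end{theorem}

\begin{proof}
Conditioning on the past of $B^H$ gives a variance at least as large as conditioning on the past of $W$. By (\ref{eqfbm}), Theorem \ref{thgauss} therefore applies on every interval with rational endpoints. The first conclusion passes to smaller intervals, and the second one to larger intervals.
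\end{proof}

\begin{corollary}\label{corbm}
Almost surely, no arc of the graph of Brownian motion is conformally removable.
\end{corollary}

\begin{remark}
Complete such an arc by two horizontal half-lines, so as to get a Jordan curve through $\infty$. Its image under the homeomorphism of Theorem \ref{thfbm} has the same conformal welding, but has positive area. Thus the welding of a Brownian graph does not determine the graph up to M\"obius transformations.
\end{remark}

\subsection{H\"older graphs}

\begin{theorem}\label{thholder}
Let $\alpha\in(0,1]$. The graphs of all $\alpha$-H\"older functions on $[0,1]$ are conformally removable if and only if $\alpha\geq2/3$.
\end{theorem}

\begin{proof}
If $\alpha\geq2/3$, the quantity in (\ref{eqcube}) is at most $C2^{n(2-3\alpha)}\leq C$. If $\alpha<2/3$, choose $H\in(\alpha,2/3)$. Almost every path of $B^H$ is $\alpha$-H\"older, and its graph is not removable by Theorem \ref{thfbm}.
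\end{proof}

\subsection{Multifractional Brownian motion}

Let $H:[0,1]\to(0,1)$ be a Lipschitz function, and let $X_t=Y(t,H(t))$ be the multifractional Brownian motion of \cite{PLV}. Its graph is removable or not according to its roughest point.

\begin{theorem}
The graph of $X$ is almost surely conformally removable if $\min H\geq2/3$. It is almost surely not removable if $\min H<2/3$.
\end{theorem}

\begin{proof}
Differentiating the kernel in (\ref{eqY}) with respect to $h$ gives
\[
E[(Y(t,h)-Y(t,h'))^2]\leq C|h-h'|^2,
\]
uniformly for $t\in[0,1]$ and $h,h'$ in a compact subinterval of $(0,1)$. With (\ref{eqfbm}), we obtain for $s<t$
\[
E[(X_t-X_s)^2]\leq C(t-s)^{2H(t)},\qquad\Var(X_t\mid\F_s)\geq\tfrac12(t-s)^{2H(t)}.
\]
If $\min H\geq2/3$, Theorem \ref{thgauss}(i) applies. Otherwise, take $t_0$ such that $H_0=H(t_0)<2/3$. Then (\ref{eqG}) holds with $H_0$ and $\eps(H_0)$ on any interval where $|H(t)-H_0|\leq\eps(H_0)/2$, and Theorem \ref{thgauss}(ii) applies.
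\end{proof}

\section{Proofs of the intermediate results}\label{secproofs}

\subsection{Proof of Proposition \ref{propcas}}\label{secproofcas}

Write $\delta=\delta(H)$ and $\eps=\delta^4$, and note that $\delta\leq1/40$. Given $w_0$, let $w_{n+1}$ be the largest power of $2$ not exceeding $w_n^{1+\delta}$. Let $r_n$ be the largest power of $2$ not exceeding $w_n^H$.

In this proof, constants depend on $f$ and $H$, but not on $n$ or $w_0$. We take $w_0$ small, so that any factor $C(n+1)$ may be absorbed in a fixed negative power of $w_n$. This is possible for all $n$ at once, because $w_n\leq w_0^{(1+\delta)^n}$. We shall use
\begin{equation}\label{eqscales}
w_n^2\leq\tfrac12w_n^{1+\delta}\leq w_{n+1}\leq w_n^{1+\delta},\qquad
\prod_{k<n}w_k\geq w_n^{1/\delta}.
\end{equation}

\medskip
\emph{Step 1: weights.}
Choose a smooth function $\chi:\R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, such that
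\[
|\chi^{(j)}|\leq C\chi^{1-j\delta}\qquad(j=1,2).
\]
An integer power, with exponent at least $1/\delta$, of any smooth cutoff has this property. For $I\in\D_n$, set
\[
\tau_n=w_n^{1-H+\delta^2},\qquad\theta_I(y)=\chi\big(L_{r_{n+1}}(y,I)/\tau_n\big).
\]
Since $\delta H/10\geq2\delta^2$, the two-scale bound (\ref{eqL}) gives
\[
|L(y,I)-L_{r_{n+1}}(y,I)|\leq Cw_n^{1-H-\eps+\delta H/10}\leq\tau_n/2.
\]
Therefore
\begin{equation}\label{eqtheta}
\begin{aligned}
\theta_I(y)>0&\ \Longrightarrow\ L(y,I)\geq\tau_n/2\ \Longrightarrow\ y\in f(I),\\
\theta_I(y)<1&\ \Longrightarrow\ L(y,I)<3\tau_n.
\end{aligned}
\end{equation}
The function $L(\cdot,I_0)$ has integral $w_0$ and is supported in an interval of length at most $Cw_0^{H-\eps}$. Its maximum thus exceeds $3\tau_0$, and $\theta_{I_0}\not\equiv0$.

Since $L_r(\cdot,I)=L(\cdot,I)*\psi_r$, the $j$-th derivative of $L_{r_{n+1}}(\cdot,I)/\tau_n$ is bounded by $Cw_n^{-2\delta^2-jH(1+\delta)}$. As $H\delta+2\delta^2<\delta$, the chain rule yields
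\begin{equation}\label{eqdtheta}
|\theta_I^{(j)}|\leq w_n^{-j(H+\delta)}\,\theta_I^{1-j\delta}\qquad(j=1,2).
\end{equation}

\medskip
\emph{Step 2: counting the children.}
Let $I\in\D_n$ and $Q_n=(w_n/w_{n+1})^{1-H}$. If $I'\prec I$ and $y\in f(I')$, then by (\ref{R1}), $f$ stays within $Cw_{n+1}^{H-\eps}$ of $y$ on $I'$. By (\ref{eqL}), the time spent by $f$ in this band during $I$ is at most $Cw_{n+1}^{H-\eps}w_n^{1-H-\eps}$. Hence
\begin{equation}\label{equp}
\#\{I'\prec I;\ y\in f(I')\}\leq CQ_nw_{n+1}^{-2\eps}\leq Q_nw_n^{-\delta^2}.
\end{equation}

Assume now that $\theta_I(y)>0$. By (\ref{eqtheta}) and the first inequality of (\ref{equp}), the children with $\theta_{I'}(y)<1$ contribute to $L(y,I)$ at most
\[
CQ_nw_{n+1}^{-2\eps}\tau_{n+1}=Cw_n^{1-H}w_{n+1}^{\delta^2-2\eps}\leq\tau_n/4.
\]
Here we used $(1+\delta)(\delta^2-2\delta^4)>\delta^2$. The children with $\theta_{I'}(y)=1$ thus contribute at least $\tau_n/4$, and each of them contributes at most $Cw_{n+1}^{1-H-\eps}$. It follows that
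\begin{equation}\label{eqlow}
S_I(y):=\sum_{I'\prec I}\theta_{I'}(y)\geq C^{-1}Q_nw_n^{\delta^2}w_{n+1}^{\eps}\geq Q_nw_n^{2\delta^2}.
\end{equation}
By continuity, this holds on the whole support of $\theta_I$.

By (\ref{eqdtheta}) and (\ref{eqscales}), each child satisfies
\begin{equation}\label{eqchild}
|\theta_{I'}^{(j)}|\leq w_n^{-j(H+2\delta)}\,\theta_{I'}^{1-j\delta}.
\end{equation}
Together with (\ref{equp}) and (\ref{eqlow}), this gives, on the support of $\theta_I$,
\begin{equation}\label{eqdS}
|S_I^{(j)}|\leq w_n^{-j(H+3\delta)}S_I\qquad(j=1,2).
\end{equation}

\medskip
\emph{Step 3: masses.}
Choose $c_0\in(0,w_0^{1-H}]$ so small that $c_0|\theta_{I_0}'|\leq1/10$. Define
\[
m_{I_0}=c_0\theta_{I_0},\qquad m_{I'}=m_I\,\frac{\theta_{I'}}{S_I}\quad(I'\prec I),
\]
with $m_{I'}=0$ off the support of $\theta_I$. These functions are smooth, because $S_I>0$ near that support and $m_I$ vanishes off it. Property (M1) follows from (\ref{eqtheta}).

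Let $I_0\supset I_1\supset\cdots\supset I_n$, with $I_k\in\D_k$. Wherever $m_{I_n}>0$, (\ref{eqlow}) and (\ref{eqscales}) give
\begin{equation}\label{eqprod}
m_{I_n}=c_0\prod_{k\leq n}\theta_{I_k}\prod_{k<n}S_{I_k}^{-1}
\leq w_n^{1-H-2\delta}\prod_{k\leq n}\theta_{I_k}.
\end{equation}
So the first part of (M2) holds with $a_n=2w_n^{1-H-2\delta}$. We also see that $m_{I_n}\leq\theta_{I_k}\leq1$ for all $k\leq n$.

Let $I'\prec I\in\D_n$. On $\{m_{I'}>0\}$, formula (\ref{eqprod}) writes $m_{I'}/c_0$ as a product of $2n+3$ factors. By (\ref{eqdtheta}), (\ref{eqchild}), (\ref{eqdS}) and the last observation, each factor $g$ satisfies
\[
|g^{(j)}|\leq3\big(w_n^{-H-3\delta}\,m_{I'}^{-\delta}\big)^j\,g\qquad(j=1,2).
\]
The product rule then gives
\[
|m_{I'}^{(j)}|\leq(6n+9)^j\,w_n^{-j(H+3\delta)}\,m_{I'}^{1-j\delta}.
\]
This extends to the support of $m_{I'}$ by continuity, and it is trivial elsewhere. Now
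\[
m_{I'}^{1-j\delta}\leq w_{n+1}^{-j\delta}\,l_{I'}\leq w_n^{-2j\delta}\,l_{I'},
\qquad\sum_{I'\prec I}l_{I'}=l_I.
\]
Thus the second part of (M2) holds with $D_n=w_n^{-H-6\delta}$.

Finally, $\sum_na_n<\infty$, and
\[
w_nD_n\Big(1+\sum_{k\leq n}a_kD_k\Big)\leq3(n+1)\big(w_n^{1-H-6\delta}+w_n^{2-3H-14\delta}\big).
\]
Both exponents are positive by (\ref{eqdelta}). The sum over $n$ therefore tends to $0$ with $w_0$, and (M3) holds for $w_0$ small enough. \qed

\subsection{Proof of Proposition \ref{propgauss}}\label{secproofgauss}

We begin with a moment inequality of John--Nirenberg type (compare \cite{Le}), for which we give a direct proof.

\begin{lemma}\label{lemmom}
Let $Z$ be a bounded continuous adapted process on $[t_0,t_1]$. Assume that there are constants $K_1\leq K_0$ such that, for all $s\in[t_0,t_1]$,
\[
E\Big[\int_s^{t_1}|Z_t|\,dt\ \Big|\ \F_s\Big]\leq K_0,\qquad
\Big|E\Big[\int_s^{t_1}Z_t\,dt\ \Big|\ \F_s\Big]\Big|\leq K_1.
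\]
Then $\big\|\int_{t_0}^{t_1}Z_t\,dt\big\|_{L^k}\leq C_k\sqrt{K_0K_1}$ for every even $k\geq4$.
\end{lemma}

\begin{proof}
Let $A_s=\int_{t_0}^sZ_t\,dt$, $A=A_{t_1}$, $A^*=\sup_s|A_s|$ and $\bar A=\int_{t_0}^{t_1}|Z_t|\,dt$. Expanding $\bar A^j$ as an integral over ordered times and conditioning successively gives $E[\bar A^j]\leq j!\,K_0^j$. By Taylor's formula,
\[
A^k=k(k-1)\int_{t_0}^{t_1}A_s^{k-2}Z_s\,(A-A_s)\,ds.
\]
Conditioning on $\F_s$ under the integral and using H\"older's inequality, we get
\[
\|A\|_k^k\leq k^2K_1\,\|A^*\|_k^{k-2}\,\|\bar A\|_{k/2}\leq C_kK_0K_1\,\|A^*\|_k^{k-2}.
\]
Since $|A_s-E[A\mid\F_s]|\leq K_1$, Doob's inequality gives $\|A^*\|_k\leq2\|A\|_k+K_1$. If $\|A\|_k\leq K_1$, there is nothing to prove. Otherwise $\|A^*\|_k\leq3\|A\|_k$, and the result follows.
\end{proof}

We now prove the proposition. Inequality (\ref{R1}) follows from the first part of (\ref{eqG}) and Kolmogorov's criterion, since all Gaussian moments are equivalent.

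To prove (\ref{R2}), set $\beta=H+\eps/2<3/4$ and
\[
\Delta_r(y,I)=L_r(y,I)-L_{r/2}(y,I)=\int_Ih(X_t)\,dt,\qquad
h=(\psi_r-\psi_{r/2})(y-\cdot).
\]
The function $h$ has integral $0$, has $L^1$ norm at most $2$, and is supported within distance $r$ of $y$. Given $\F_s$, the variable $X_t$ is Gaussian with standard deviation $\varsigma\geq C^{-1}(t-s)^\beta$. Its density is bounded by $C/\varsigma$ and is $C/\varsigma^2$-Lipschitz. Hence
\begin{align*}
E\big[|h(X_t)|\mid\F_s\big]&\leq C(t-s)^{-\beta},\\
\big|E[h(X_t)\mid\F_s]\big|&\leq C\min(\varsigma^{-1},r\varsigma^{-2})\leq Cr^{1/4}(t-s)^{-5\beta/4}.
\end{align*}
Since $5\beta/4<1$, Lemma \ref{lemmom} applies with
\[
K_0=C|I|^{1-\beta},\qquad K_1=\min\big(K_0,\ Cr^{1/4}|I|^{1-5\beta/4}\big).
\]
It gives the two-scale moment bound
\begin{equation}\label{eqmom}
\|\Delta_r(y,I)\|_{L^k}\leq C_k\,r^{1/8}\,|I|^{1-9\beta/8}.
\end{equation}

For $r=2^{-m}$, let $\Omega_m$ be the event that
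\[
|\Delta_r(y,I)|>r^{1/8-\eps/4}\,|I|^{1-9\beta/8}
\]
for some dyadic interval $I$ with $|I|^H\geq r$ and some $y\in2^{-3m}\mathbf Z\cap[-m,m]$. There are at most $2^{1+m/H}(2m+1)2^{3m}$ such pairs $(I,y)$. By (\ref{eqmom}) and Markov's inequality,
\[
P(\Omega_m)\leq C_k\,(2m+1)\,2^{m(3+1/H-k\eps/4)}.
\]
This is summable when $k$ is large. By the Borel--Cantelli lemma, almost surely only finitely many $\Omega_m$ occur.

The function $\Delta_r(\cdot,I)$ is $C|I|r^{-2}$-Lipschitz, so moving $y$ to the nearest grid point changes it by at most $C|I|r$. It vanishes for $|y|>m$ as soon as $m>1+\sup|X|$. The finitely many remaining values of $m$ only affect the constant. Thus, almost surely, there is a constant $C$ such that, for all dyadic $I$ and all $r=2^{-m}\leq|I|^H$,
\[
\sup_y|\Delta_r(y,I)|\leq Cr^{1/8-\eps/4}|I|^{1-9\beta/8}
=C\Big(\frac r{|I|^H}\Big)^{1/8-\eps/4}|I|^{1-H-9\eps/16-H\eps/4}.
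\]
Since $1/8-\eps/4\geq1/10$ and $9/16+H/4<1$, this implies (\ref{R2}). \qed

\begin{thebibliography}{99}

\bibitem{AB} L. Ahlfors and L. Bers, Riemann's mapping theorem for variable metrics, \emph{Ann. of Math.} 72 (1960), 385--404.

\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.

\bibitem{Be} S. M. Berman, Local nondeterminism and local times of Gaussian processes, \emph{Indiana Univ. Math. J.} 23 (1973), 69--94.

\bibitem{Bi} C. J. Bishop, Some homeomorphisms of the sphere conformal off a curve, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 19 (1994), 323--338.

\bibitem{DM} C. Doherty and J. Miller, The Sobolev removability of the graph of one-dimensional Brownian motion, preprint, 2023.

\bibitem{Ge} F. W. Gehring, The definitions and exceptional sets for quasiconformal mappings, \emph{Ann. Acad. Sci. Fenn. Ser. A I} 281 (1960).

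\bibitem{GH} D. Geman and J. Horowitz, Occupation densities, \emph{Ann. Probab.} 8 (1980), 1--67.

\bibitem{HLV} E. Herbin and J. L\'evy V\'ehel, Stochastic 2-microlocal analysis, \emph{Stochastic Process. Appl.} 119 (2009), 2277--2311.

\bibitem{JS} P. W. Jones and S. K. Smirnov, Removability theorems for Sobolev functions and quasiconformal maps, \emph{Ark. Mat.} 38 (2000), 263--279.

\bibitem{Ka} R. Kaufman, Fourier--Stieltjes coefficients and continuation of functions, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 9 (1984), 27--31.

\bibitem{KMS} K. Kavvadias, J. Miller and L. Schoug, Conformal removability of SLE$_4$, preprint, 2022.

\bibitem{Le} K. L\^e, Quantitative John--Nirenberg inequality for stochastic processes of bounded mean oscillation, preprint, 2022.

\bibitem{MVN} B. B. Mandelbrot and J. W. Van Ness, Fractional Brownian motions, fractional noises and applications, \emph{SIAM Rev.} 10 (1968), 422--437.

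\bibitem{PLV} R. F. Peltier and J. L\'evy V\'ehel, Multifractional Brownian motion: definition and preliminary results, INRIA Research Report 2645, 1995.

\bibitem{Te} N. Tecu, Removability of H\"older graphs for continuous Sobolev functions, preprint, 2010.

\bibitem{Yo} M. Younsi, On removable sets for holomorphic functions, \emph{EMS Surv. Math. Sci.} 2 (2015), 219--254.

\end{thebibliography}

\end{document}
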